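\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathbb O}
\newcommand{\K}{\mathbb K}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\tH}{\widetilde H}
\newcommand{\tC}{\widetilde C}

\title{Adelic Jeffrey--Kirwan localization and the cohomology of unitary Hitchin systems}
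\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a localization formula of Jeffrey--Kirwan type in which the non-compact quotient is the stack of vector bundles on a curve over a finite field. Divergent integrals are defined by their expansions in the cusps. The integral attached to the ADHM data becomes a sum over Young diagrams, and each diagram contributes one $L$-function for each hook. We apply the formula to Higgs bundles for the unitary group scheme of an unramified double cover, with generic semisimple residues. In every rank and genus we obtain a closed formula for the Betti numbers of the moduli space, refined by the perverse filtration. It is the Dolbeault counterpart of a conjecture of C.~Shu on twisted character varieties.
\end{abstract}

\section{Introduction}

Let $\pi:\tC\to C$ be a connected unramified double cover of a smooth projective complex curve of genus $g\ge1$, with involution $\tau$. Fix distinct points $p_1,\dots,p_k\in C$, $k\geq 1$, with lifts $\tilde p_j$, and put $D=\sum p_j$. A \emph{unitary Higgs bundle} of rank $n$ consists of a rank $n$ bundle $\mathcal E$ on $\tC$, an isomorphism $\mathsf h:\mathcal E\to\tau^*\mathcal E^\vee$ with $\tau^*\mathsf h^\vee=\mathsf h$, and an $\mathsf h$-skew field $\Phi\in H^0(\End\mathcal E\otimes\pi^*K_C(D))$. These are the Higgs bundles for the outer form of $GL_n$ defined by $\pi$. We require the residue at $\tilde p_j$ to be semisimple, with distinct eigenvalues $\zeta_{j,i}$ of multiplicities $\mu_{j,i}$.

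A \emph{multiplicity vector of rank $r$} is an array $\nu=(\nu_{j,i})$ of non-negative integers with $\sum_i\nu_{j,i}=r$ for all $j$. We write $\zeta\cdot\nu=\sum\zeta_{j,i}\nu_{j,i}$ and $x^\nu=\prod x_{j,i}^{\nu_{j,i}}$. We assume that $\mu_{1,i}=1$ for all $i$, and that
\begin{equation}\label{generic}
\zeta\cdot\nu\ne\zeta\cdot\nu'\quad\text{if $\nu,\nu'$ have the same positive rank and }\nu+\nu'\le\mu .
\end{equation}
This holds for general $\zeta$. The moduli stack $\M_\mu$ is then smooth, Deligne--Mumford and, if non-empty, of dimension
$$2m_\mu=n^2(2g-2+k)-\sum\mu_{j,i}^2 .$$
It is a hyperk\"ahler quotient of an infinite-dimensional affine space. Its Hitchin map $f:\M_\mu\to B_\mu$ is proper and defines the perverse filtration $P$ on $H^*_c(\M_\mu,\mathbb Q)$. We number $P$ so that the summands of $Rf_*\mathbb Q$ have perversities $0,\dots,2m_\mu$.

For a box of a partition $\lambda$ let $a$, $l$ and $h=a+l+1$ be its arm, leg and hook length. Let $\tH_\lambda$ be the modified Macdonald polynomial and $X_j=(x_{j,1},x_{j,2},\dots)$. Put
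$$
\mathsf Z_g(T)=\frac{(1+tT)^{2g}}{(1-T)(1-t^2T)},\qquad
\mathsf L_h(T)=\begin{cases}\mathsf Z_g(T)& h\text{ even},\\ (1+tT)^{2g-2}& h\text{ odd},\end{cases}
$$
\begin{align*}
\Omega&=\sum_\lambda\ \prod_{\square\in\lambda}Q^{(1-g)(2l+1)}\,\mathsf L_h(t^{2a}Q^h)\ \prod_{j=1}^k\tH_\lambda[X_j;t^2Q,Q^{-1}],\\
\Omega_*&=\sum_\lambda\ \prod_{\square\in\lambda}Q^{(2-2g)(2l+1)}\,\mathsf Z_{2g-1}(t^{2a}Q^h)\ \prod_{j=1}^k\tH_\lambda[X_j;t^2Q,Q^{-1}]^2 .
\end{align*}

\begin{thm}\label{main}
With $[x^\mu]$ denoting the coefficient of $x^\mu$,
$$
\sum_{p,i}\dim\Gr^P_pH^i_c(\M_\mu,\mathbb Q)\,Q^pt^i=(t^2Q)^{m_\mu}\,[x^\mu]\,\frac{\Omega^2}{\Omega_*}.
$$
In particular the right hand side is a polynomial with non-negative integer coefficients, and its value at $Q=1$ is the compactly supported Poincar\'e polynomial of $\M_\mu$.
\end{thm}

The proof rests on a localization formula over a finite field $\Fq$. Let $\eta$ be an unramified character with $\eta^2=1$. In Theorem \ref{flags} we prove, together with a version with flags, that
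$$
\oint_{\mathrm{Bun}_n}\#\{(\theta,s):\theta\in\End E\text{ nilpotent},\ s\in H^0(E)\}\;\eta(\det E)\,Q^{\chi(E)}
=\sum_{\lambda\vdash n}\prod_{\square\in\lambda}Q^{(1-g)(2l+1)}L(\eta^h,q^aQ^h).
$$
The sum over bundles on the left diverges, and $\oint$ is its regularization, defined in section \ref{theta}.

This follows the plan of Szil\'agyi \cite{Sz}. Extending \cite{JK} and \cite{HP}, he defined integrals on non-compact quotients formally and computed them by residues. For the ADHM data he found that the surviving poles are Young diagrams. For finite-dimensional quiver varieties the cohomology ring is now well understood \cite{MN,OA}. For Higgs bundles, the Betti numbers for $GL_n$ are due to Schiffmann \cite{Sc} and Mellit \cite{Me}. We know of no earlier closed formula, in unbounded rank and arbitrary genus, for a group which is not an inner form of type $A$.

Shu \cite{Sh} computed the $E$-polynomials of the corresponding $GL_n\rtimes\langle\sigma\rangle$-character varieties. He conjectured a formula of the shape $\Omega^2/\Omega_*$ for their mixed Hodge polynomials, in analogy with \cite{HLRV}. Theorem \ref{main} concerns the perverse filtration. We do not prove $P=W$ for these spaces, so Shu's statement about weights is not settled here. We do not treat branched covers.

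Several ideas are borrowed. The regularization is modelled on Arthur's truncation \cite{Ar} and on Brion's formula for polytopes \cite{Br}, and our integrals are Lie algebra versions of those of Jacquet and Zagier \cite{JZ}. For $\eta=1$ the sum over diagrams is the ADHM series proposed in \cite{CDP,Mo,CDDP}; see \cite{Mon} for a $K$-theoretic derivation. Recognizing Macdonald polynomials by a computation on $\mathbb P^1$ is an idea of \cite{Me}. Hilbert schemes encode perverse filtrations by \cite{MY,MS}, and their quadratic twists were related to unitary groups by Yun \cite{Y}.

Section \ref{sums} regularizes sums over a lattice. Section \ref{theta} applies this to theta functions, which are exponential in each cusp. Section \ref{loc} contains the localization theorem and evaluates its terms. In section \ref{app} we deduce Theorem \ref{main}.

\section{Regularized sums}\label{sums}

This section supplies the substitute for the iterated residue. We fix $q>1$ and put $\Lambda=(\frac1{n!}\mathbb Z)^n$. For a non-empty $I\subset\{1,\dots,n\}$ let $\one_I$ be its indicator vector. A \emph{denominator} is a finite product of factors $1-cz^{\one_I}$ with $c\in q^{\frac12\mathbb Z}$.

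\begin{definition}
For $F:\Lambda\to\mathbb C$ let $\widehat F=\sum F(\sigma)z^\sigma$. If $\D\widehat F$ has finite support for some denominator $\D$, we put $\Reg F=(\D\widehat F)/\D$.
\end{definition}

This rational function is independent of $\D$ and linear in $F$. It equals $\widehat F$ at points where that series converges absolutely and $\D\neq0$.

For an integer $r\ge0$, the \emph{forms} are the affine functions $\sigma_i$, $\sigma_i-\sigma_j$ and $\sigma_i-\sigma_j-r$, with $i\neq j$. For $v\in\mathbb R^n$ put
$$\St_T(v)=\{\sigma: w(\sigma)\operatorname{sgn}w(v)>T\text{ for all forms $w$ with }w(v)\ne0\}.$$
We regard each form as an edge on $\{0,1,\dots,n\}$, with $\sigma_i$ joining $i$ to $0$. We call $I$ a \emph{direction} of $v$ if every form vanishing at $v$ also vanishes at $v+\one_I$. If the graph of the forms vanishing at $v$ is disconnected, a component not containing $0$ is a direction. Otherwise we call $v$ a \emph{vertex}. There are finitely many vertices. For $r=0$ the only one is $0$. For $r>0$ they are the points $r\mathbf c$, where the entries of $\mathbf c\in\mathbb Z^n$ fill an interval containing $0$.

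\begin{lemma}\label{star}
Given $T$ there is an $R$ with the following property. If $r=0$ or $r>R$, every $\sigma$ lies in $\St_T(v)$ for some $v$ with $|\sigma-v|_\infty\le R$.
\end{lemma}

\begin{proof}
Let $M$ bound the number of forms. Put $T_e=(4n)^eT$ and $R=T_{M+1}$. For some $e\le M$, no value $|w(\sigma)|$ lies in $(T_e,T_{e+1}]$. Call $w$ small if $|w(\sigma)|\le T_e$, and choose a spanning forest in the graph of small forms. Let $v$ be the zero of the forms in this forest which agrees with $\sigma$ at one node of each component not containing $0$. Then $|v-\sigma|_\infty\le nT_e$.

A small form has $w(v)\in r\mathbb Z$ and $|w(v)|\le(2n+1)T_e$, so it vanishes at $v$. Any other form has $|w(\sigma)|>4nT_e$, so it has the same sign at $\sigma$ and $v$.
\end{proof}

\begin{definition}
$F$ is \emph{$r$-conical}, with constants $T$ and $J$, if the following holds for every $v$ and every direction $I$ of $v$. There is $j\in\frac12\mathbb Z$ with $|j|\le J$ such that $F(\sigma)=q^jF(\sigma-\one_I)$ whenever both arguments lie in $\St_T(v)$.
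\end{definition}

\begin{prop}\label{support}
Let $\D$ be a denominator divisible by all $1-q^jz^{\one_I}$ with $|j|\le J$. There is an $R$, depending only on $T$ and $\D$, such that for $r=0$ or $r>R$ and any $r$-conical $F$, the series $\D\widehat F$ is supported within distance $R$ of the vertices.
\end{prop}

\begin{proof}
Let the exponents of $\D$ lie in $[0,\rho]^n$, and apply Lemma \ref{star} with $T+2\rho$. The coefficient of $z^\sigma$ in $\D\widehat F$ then involves only values of $F$ on $\St_T(v)$. If $v$ has a direction, one factor of $\D$ kills this coefficient.
\end{proof}

So $\Reg F$ exists for every $0$-conical $F$. Let $d_+(\sigma)$ and $d_-(\sigma)$ be the sums of the positive and of the negative entries of $\sigma$.

\begin{corollary}\label{twosided}
If $F$ is $0$-conical, the series $\sum F(\sigma)Q_+^{d_+(\sigma)}Q_-^{d_-(\sigma)}$ in $Q_+$ and $Q_-^{-1}$ is the expansion of a rational function. Its restriction to $Q_+=Q_-=Q$ is defined and equals $\Reg F(Q,\dots,Q)$.
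\end{corollary}

\begin{proof}
The restriction of $F$ to each orthant is again $0$-conical. On an orthant, substitute $Q_+$ or $Q_-$ for each $z_i$. The factors of the denominator become $1-cQ_+^uQ_-^{u'}$ with $u+u'>0$, and these do not vanish on the diagonal.
\end{proof}

\section{Theta integrals}\label{theta}

Here we cut the stack of bundles along its cusps and define $\oint$. In this section and the next, $C$ is a smooth projective geometrically connected curve of any genus $g$ over $\Fq$, with $q$ odd. Its function field, adeles and integral adeles are $\K$, $\A$ and $\OO$. Let $\eta$ be a character of $\mathrm{Pic}(C)$ with $\eta^2=1$. We assume that $C$ has distinct rational points $p_0,\dots,p_k$ and a theta characteristic $\kappa$, and that $\eta$ is trivial on all of these. Let $\varpi$ be the inverse of a uniformizer at $p_0$.

Let $G=\prod_cGL(V_c)$ have total rank $n$. Put $[G]=G(\K)\backslash G(\A)$ and give $G(\OO)$ volume $1$. An element $\gamma\in G(\A)$ defines bundles $E_c$ with $q^{\deg E_c}=|\det\gamma_c|$. Their Harder--Narasimhan slopes, listed decreasingly in each block, form a vector $\sigma(\gamma)\in\Lambda$. We call vectors which are weakly decreasing in each block \emph{dominant}. We use characters
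$$\omega(\gamma)=\prod\omega_c(\det E_c),\qquad \omega_c=\eta_c\,y_c^{\deg},\qquad \eta_c\in\{1,\eta\}.$$
We always take $y$ such that $\prod y_c^{u_c}\notin\pm q^{\frac12\mathbb Z}$ for all non-zero vectors $u$ of non-negative integers.

We consider two kinds of $G$-varieties $Y\subset N$.
\begin{enumerate}
\item[(A)] $Y=N$ is a direct sum of representations $\Hom(V_b,V_c)$, $V_c$ and $V_c^*$.
\item[(B)] $G=GL(V)$, $N=\mathfrak{gl}(V)\oplus V$, and $Y$ consists of the pairs $(\theta,s)$ in which $\theta$ has a given characteristic polynomial over $\K$.
\end{enumerate}
For a locally constant compactly supported function $\varphi$ on $N(\A)$ put
$$
\Theta_\varphi(\gamma)=\sum_{\xi\in Y(\K)}\varphi(\gamma^{-1}\xi),\qquad
F_\varphi(\sigma)=\int_{\gamma\in[G],\ \sigma(\gamma)=\sigma}\Theta_\varphi(\gamma)\,\eta(\gamma)\,d\gamma ,
$$
where $\eta(\gamma)=\prod\eta_c(\det E_c)$. The domain of integration is compact.

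In case (B) with $\theta$ nilpotent we also put $\varphi_r(\theta,s)=\varphi(\varpi^r\theta,s)$. In all other cases $r=0$.

\subsection{Behaviour in a cusp}

Each coordinate of $N$ has a weight $\sigma_i-\sigma_j$ or $\pm\sigma_i$. We subtract $r$ from the weights of the coordinates of $\theta$. For dominant $v$, let $N^0$ and $N^+$ be spanned by the coordinates whose weight is zero, respectively positive, at $v$. Let $G_vU$ be the parabolic subgroup defined by $v$. Giving $N^+(\OO)$ volume $1$, we put
$$\varphi^v(\xi)=\int_{G(\OO)}\int_{N^+(\A)}\varphi(o^{-1}(\xi+\xi'))\,d\xi'\,do,\qquad \xi\in N^0(\A).$$

\begin{lemma}\label{cusp}
There is a $T$, depending only on $\varphi$, such that for $r=0$ or $r>T$, dominant $v$ and $\sigma\in\St_T(v)$,
\begin{equation}\label{cuspeq}
F_{\varphi_r}(\sigma)=q^{(1-g)(\dim N^+-\dim U)}\int_{\ell\in[G_v],\ \sigma(\ell)=\sigma}\frac{|\det(\ell|N^+)|}{|\det(\ell|\mathrm{Lie}\,U)|}\,\eta(\ell)\sum_{\xi\in(Y\cap N^0)(\K)}(\varphi_r)^v(\ell^{-1}\xi)\,d\ell .
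\end{equation}
Hence $F_{\varphi_r}$ is $r$-conical, with constants independent of $r$.
\end{lemma}

\begin{proof}
Choose an effective divisor $D_0$ such that $\varphi$ is supported on $N(\OO(D_0))$ and is invariant under translation by $N(\OO(-D_0))$. Take $T>\deg D_0+2g$. Write $\gamma=u\ell o$ with $u\in U(\A)$, $\ell\in G_v(\A)$, $o\in G(\OO)$, and suppose $\sigma(\ell)\in\St_T(v)$.

Consider the bundle associated with $N$, with its $\theta$-summand twisted by $-rp_0$. It is filtered by $N^+\subset N^+\oplus N^0\subset N$. There are no maps from a bundle to one whose slopes are all smaller. So the top quotient has no sections after twisting by $D_0$, and by Serre duality $N^+(-D_0)$ has no $H^1$.

By the first fact, only points of $N^+\oplus N^0$ contribute to $\Theta_{\varphi_r}(\gamma)$. We have $Y\cap(N^+\oplus N^0)=N^+\times(Y\cap N^0)$: for $r=0$ the characteristic polynomial depends only on the diagonal blocks, and for $r>0$ these $\theta$ are strictly triangular. By the second fact, the sum over $N^+(\K)$ is invariant under translation by $N^+(\A)$, so it equals its mean value. As $U$ acts trivially on $(N^+\oplus N^0)/N^+$, we get
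\begin{equation}\label{pointwise}
\Theta_{\varphi_r}(\gamma)=q^{(1-g)\dim N^+}|\det(\ell|N^+)|\sum_{\xi\in(Y\cap N^0)(\K)}\int_{N^+(\A)}\varphi_r(o^{-1}(\ell^{-1}\xi+\xi'))\,d\xi'.
\end{equation}
The Harder--Narasimhan filtration is unique, so the stratum $\sigma(\gamma)=\sigma$ of $[G]$ is the stratum $\sigma(\ell)=\sigma$ of $(G_vU)(\K)\backslash G(\A)$. Integrating in Iwasawa coordinates gives (\ref{cuspeq}).

If $I$ is a direction of $v$, then $\varpi^{\one_I}$ is central in $G_v$ and acts trivially on $N^0$. Translation by it multiplies (\ref{cuspeq}) by $q^j$ with $|j|\le\dim N+\dim G$. If $v$ is not dominant, $F_{\varphi_r}$ vanishes on $\St_T(v)$.
\end{proof}

\begin{definition}
$\oint\Theta_\varphi\,\omega$ is the value of $\Reg F_\varphi$ at $z_i=y_c$, for $i$ in the block $c$.
\end{definition}

It is a rational function of $y$. It depends only on the function $\Theta_\varphi\,\omega$ on $[G]$.

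\subsection{Equivariance and uniqueness}

\begin{lemma}\label{equiv}
Replacing $\varphi(\xi)$ by $\varphi(\gamma_0^{-1}\xi)$, where $\gamma_0\in G(\A)$, multiplies $\oint\Theta_\varphi\,\omega$ by $\omega(\gamma_0)^{-1}$.
\end{lemma}

\begin{proof}
The new theta function is $\Theta_\varphi(\gamma\gamma_0)$. The difference $\rho=\sigma(\gamma\gamma_0^{-1})-\sigma(\gamma)$ takes finitely many values. Split $F_\varphi=\sum_\rho F^\rho$ accordingly. The function attached to the new test function is $\eta(\gamma_0)\sum_\rho F^\rho(\sigma-\rho)$, and $\eta(\gamma_0)z^\rho$ specializes to $\omega(\gamma_0)^{-1}$. So it suffices to show that each $F^\rho$ is $0$-conical.

Write $\gamma=u\ell o$ and $o\gamma_0^{-1}=u'\ell'o'$, with $\ell'$ in a compact set. For $T$ large and $\sigma(\ell)\in\St_T(v)$ we have $\rho=\sigma(\ell\ell')-\sigma(\ell)$. This is independent of $u$ and invariant under $\ell\mapsto\varpi^{\one_I}\ell$. Now use (\ref{pointwise}).
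\end{proof}

Let $p$ be a rational point of $C$. We call a point of $Y(\K_p)$ \emph{split} if it is fixed by some $\gamma\in G(\K_p)$ such that the numbers $\log|\det\gamma_c|$ are non-negative and not all zero. By an \emph{equivariant functional} we mean a linear functional on test functions on $Y(\K_p)$ which transforms as in Lemma \ref{equiv}.

\begin{lemma}\label{unique}
Suppose that $G(\K_p)$ has finitely many orbits on $Y(\K_p)$.
\begin{enumerate}
\item The space of equivariant functionals is finite-dimensional. If all points are split it is zero, and then $\oint\Theta_\varphi\,\omega=0$.
\item Suppose that $Y^\circ\subset Y$ is open and $G$-stable, that $Y^\circ(\K_p)$ is one orbit, and that all other points are split. Then this space has dimension at most one. Let $\Theta^\circ_\varphi$ be the part of $\Theta_\varphi$ coming from $Y^\circ$. If $\int_{[G]}\Theta^\circ_\varphi\,\omega$ converges absolutely for all $\varphi$ and all $y$ in an open set, then it equals $\oint\Theta_\varphi\,\omega$ there.
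\end{enumerate}
\end{lemma}

\begin{proof}
An orbit with stabilizer $H$ carries at most one equivariant functional up to a scalar. It carries none unless $\omega|_H$ is a modulus character \cite[\S\S1, 6]{BZ}. By our assumption on $y$, split orbits carry none. Filtering by orbits proves the statements on dimensions. It also shows that in (2) a functional is determined by its restriction to the open orbit.

Fix $\varphi$ away from $p$. Both integrals in (2) are equivariant functionals of $\varphi_p$. They agree when $\varphi_p$ is supported on the open orbit, because then $\Theta_\varphi=\Theta^\circ_\varphi$.
\end{proof}

\section{Adelic Jeffrey--Kirwan theorem}\label{loc}

We now take case (B) with $\theta$ nilpotent, and $\omega=\eta\,Q^{\deg}$ with $Q$ transcendental. We first reduce the integral to graded data, then evaluate the graded integrals, and finally insert flags.

\subsection{Reduction to Young diagrams}

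Let $\mathbf n=(n_c)_{c\in\mathbb Z}$ be a dimension vector with sum $n$. Put
$$G_{\mathbf n}=\prod GL(V_c),\qquad N_{\mathbf n}=V_0\oplus\bigoplus\Hom(V_c,V_{c+1}),\qquad \dim V_c=n_c .$$
This is the representation space of the quiver with vertices $\mathbb Z$ and arrows $c\to c+1$, together with a framing vertex $\infty$ of dimension one and an arrow $\infty\to0$. A partition $\lambda$ defines a dimension vector: $n_c$ is the number of its boxes of content $c$, where content is column minus row. The following is the graded form of the classification in \cite{AH}.

\begin{lemma}\label{orbits}
Orient the framed quiver arbitrarily and work over any field. There are finitely many orbits, and an indecomposable representation has only scalar endomorphisms. For the orientation above, indecomposables exist only in the dimension vectors of partitions.
\end{lemma}

\begin{proof}
By duality we may assume that the framing is a vector $s\in V_0$. The unframed representation is a sum of interval modules $M_J$. After an automorphism, $s$ is the sum of the standard generators of one copy each of some distinct $M_J$ with $0\in J$. This gives finitely many orbits.

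If the framed representation is indecomposable, there are no other summands. A non-zero map $M_J\to M_{J'}$ is non-zero on all of $J\cap J'$, hence at $0$. It could therefore be used to remove $J'$ from $s$. So there are no such maps, and an endomorphism is diagonal, hence scalar.

For the orientation above, the absence of maps means that the intervals are strictly nested. They are then the diagonal hooks of a partition.
\end{proof}

A decomposable representation is split in the sense of section \ref{theta}, since we can scale an unframed summand.

For a dimension vector $\mathbf n$, let $\mathbf c$ be the decreasing vector having $n_c$ entries equal to $c$. For $v=r\mathbf c$ with $r>0$ we have $G_v=G_{\mathbf n}$ and $N^0=N_{\mathbf n}$, and the subspace $N^+$ does not depend on $r$. Write $\varphi^{\mathbf n}$ for the function $\varphi^v$ formed with this $N^+$. A direct computation gives
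$$
\frac{|\det(\ell|N^+)|}{|\det(\ell|\mathrm{Lie}\,U)|}=\prod|\det\ell_c|^{\beta_c},\qquad \beta_c=n_{c+1}-n_{c-1}+[c>0],
$$
$$
s_{\mathbf n}:=\dim N^+-\dim U=\sum_{c>0}n_c-\sum n_cn_{c+1},
$$
where $[c>0]$ is $1$ or $0$. Let $\omega_{\mathbf n}$ be the character of $G_{\mathbf n}$ with components $\eta\cdot(q^{\beta_c}Q)^{\deg}$. For the dimension vector of a partition we use the index $\lambda$.

\begin{thm}\label{JK}
For every test function $\varphi$,
$$
\oint\Theta_\varphi\,\omega=\sum_{\lambda\vdash n}q^{(1-g)s_\lambda}\oint\Theta_{\varphi^\lambda}\,\omega_\lambda ,
$$
where the integrals on the right belong to $(G_\lambda,N_\lambda)$.
\end{thm}

\begin{proof}
We first treat $\varphi_r$ for large $r$. In (\ref{cuspeq}) take $v=r\mathbf c$ and substitute $\ell=\varpi^{r\mathbf c}\ell'$. On $\St_T(r\mathbf c)$ this gives
$$F_{\varphi_r}(\sigma)=q^{ru_{\mathbf n}}F'_{\mathbf n}(\sigma-r\mathbf c).$$
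Here $u_{\mathbf n}$ is an integer, and $F'_{\mathbf n}$ is $F_{\varphi^{\mathbf n}}$ multiplied by $q^{(1-g)s_{\mathbf n}}\prod_cq^{\beta_c\deg E_c}$. The function $F'_{\mathbf n}$ is $0$-conical and independent of $r$.

Choose one denominator $\D$ to which Proposition \ref{support} applies for all $F_{\varphi_r}$ and all $F'_{\mathbf n}$. Then $\D\widehat F_{\varphi_r}$ is supported in balls of fixed radius around the vertices. For large $r$ these balls are disjoint and lie deep inside the corresponding stars. Non-dominant vertices contribute nothing. Hence
$$\D\widehat F_{\varphi_r}=\sum_{\mathbf n}q^{ru_{\mathbf n}}z^{r\mathbf c}\,\D\widehat F'_{\mathbf n}.$$
Divide by $\D$ and put $z_i=Q$. By Lemmas \ref{unique}(1) and \ref{orbits}, only partitions contribute. So for $r\gg0$,
\begin{equation}\label{twisted}
\oint\Theta_{\varphi_r}\,\omega=\sum_{\lambda\vdash n}\bigl(q^{u_\lambda}Q^{\sum cn_c}\bigr)^r\,q^{(1-g)s_\lambda}\oint\Theta_{\varphi^\lambda}\,\omega_\lambda .
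\end{equation}

We may assume that $\varphi$ is the product of a function at $p_0$ and a function at the other places. There are finitely many orbits of pairs $(\theta,s)$ with $\theta$ nilpotent, by the first argument in Lemma \ref{orbits} applied to Jordan blocks. So the equivariant functionals at $p_0$ form a finite-dimensional space, on which $\varphi\mapsto\varphi_1$ acts invertibly. The left side of (\ref{twisted}), as a function of $r\in\mathbb Z$, therefore satisfies a linear recurrence with non-zero constant term. So does the right side. They agree for large $r$, hence for $r=0$.
\end{proof}

\subsection{The contribution of a diagram}

For $\omega=\eta'y^{\deg}$ with $\eta'\in\{1,\eta\}$ put
$$L(\omega,T)=L(\eta',yT),\qquad \Xi(\omega)=(yq^{-1/2})^{1-g}L(\omega,q^{-1/2}).$$
Here $L(1,T)$ is the zeta function of $C$. For a bundle $W$ put $\vartheta(W)=q^{h^0(W)-\chi(W)/2}$. Serre duality gives $\vartheta(W)=\vartheta(W^\vee\otimes K_C)$. So, with $E_\infty=\mathcal O$, the integral
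$$
\mathcal I_\lambda(\omega)=\oint\ \prod_{i\to j}\vartheta\bigl(\Hom(E_i,E_j)\otimes\kappa\bigr)\prod_c\omega_c(\det E_c)
$$
over $[G_\lambda]$ does not depend on the orientation of the quiver. For each orientation it is an integral of type (A). For a box $\square$ let $\omega^\square$ be the product of the $\omega_c$ over the contents $c$ in its hook.

We also use the boundary sequence of $\lambda$,
$$e_{c+1/2}=n_{c+1}-n_c+[c\ge0]\in\{0,1\}.$$
Boxes correspond to pairs $i<j$ with $e_i=1$ and $e_j=0$. The hook has the contents lying between $i$ and $j$, and the arm is the number of $1$'s strictly between them.

\begin{lemma}\label{hooks}
$\mathcal I_\lambda(\omega)=q^{(g-1)\sum_c\binom{n_c}2}\prod_{\square\in\lambda}\Xi(\omega^\square)$.
\end{lemma}

\begin{proof}
For a partition, $\dim N_\lambda-\dim G_\lambda=n_0-\frac12\sum(n_c-n_{c+1})^2=0$. Fix an orientation for which there is an indecomposable $\xi_0$. By Lemma \ref{orbits}, the orbit map $\gamma\mapsto\gamma^{-1}\xi_0$ identifies $G_\lambda$ with an affine open subset $\{\mathsf f\neq0\}$ of $N_\lambda$, where $\mathsf f$ is a semi-invariant. All other points are decomposable.

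The entries of $\gamma^{\pm1}$ are polynomials in $\xi=\gamma^{-1}\xi_0$ and $1/\mathsf f(\xi)$. So at a place with residue field $\mathbb F_{q'}$, the conditions that $\xi$ be integral and $\mathsf f(\xi)$ have valuation $j$ leave at most $q'^{\,Aj}$ lattices, with degrees bounded by $Aj$. Here $A$ is a constant. Hence the sum over quiver bundles which are generically indecomposable converges absolutely on an open set of $y$.

The quiver is a tree, so every test function is dominated by a multiple of a translate of the standard one. By Lemma \ref{unique}(2), this sum equals $\mathcal I_\lambda$ wherever it converges absolutely. If some orientation has no indecomposable, then $\mathcal I_\lambda=0$.

We argue by induction, starting from $\mathcal I_\emptyset=1$. Let $\lambda'$ be obtained by removing a corner of content $c$. Put $u=n_c$ and $W=\bigoplus E_j\otimes\kappa^{-1}$, summed over the neighbours $j$ of $c$. Then $W$ has rank $w=2u-1$. Make $c$ a sink for $\lambda$ and a source for $\lambda'$. Since $\mathcal I_{\lambda'}\ne0$, there is an indecomposable for $\lambda'$. The reflection functor \cite{BGP} matches it with an indecomposable for $\lambda$.

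Fix the data away from $c$. In both sums we first choose an exact sequence of bundles $0\to W'\to W\to W''\to0$, where $W''$ has rank $u$ and the generic fibre satisfies the indecomposability condition. For $\lambda$ we then choose $E_c\supset W''$ of the same rank. For $\lambda'$ we choose $E_c\subset W'\otimes K_C$ of the same rank, and we use the character $\omega_c^{-1}$. The standard count of lattices gives the respective weights
$$
q^{-\chi(W,W'')/2}\,\omega_c(\det W'')\prod_{i=0}^{u-1}L(\omega_c,q^{i-w/2}),
$$
$$
q^{-\chi(W',W)/2}\,\omega_c^{-1}\bigl(\det(W'\otimes K_C)\bigr)\prod_{i=0}^{u-2}L(\omega_c,q^{i-w/2}).
$$
Since $\chi(W,W'')-\chi(W',W)=(1-g)(2u-1)$, their ratio is
$$q^{(g-1)(u-1)}\,\Xi(\omega_c)\prod_j\omega_c(\det E_j).$$
The same factorization holds for absolute values, so the second sum converges where the first does. Therefore
$$\mathcal I_\lambda(\omega)=q^{(g-1)(u-1)}\,\Xi(\omega_c)\,\mathcal I_{\lambda'}(\omega'),\qquad \omega'_c=\omega_c^{-1},\quad\omega'_{c\pm1}=\omega_{c\pm1}\omega_c ,$$
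with the other components unchanged.

Write $\omega_b=\upsilon_{b-1/2}/\upsilon_{b+1/2}$ for all $b$. The box $(i,j)$ then has $\omega^\square=\upsilon_i/\upsilon_j$. Passing to $(\lambda',\omega')$ exchanges the positions $c\pm\frac12$ in both sequences $e$ and $\upsilon$. So the hook characters of $(\lambda,\omega)$ are those of $(\lambda',\omega')$ together with $\omega_c$.
\end{proof}

\begin{prop}\label{hookprod}
Let $\varphi$ be the indicator function of $N(\OO)$. The term of $\lambda$ in Theorem \ref{JK}, multiplied by $Q^{n(1-g)}$, is
$$\mathcal H_\lambda(C,\eta)=\prod_{\square\in\lambda}Q^{(1-g)(2l+1)}L(\eta^h,q^aQ^h).$$
\end{prop}

\begin{proof}
The theta function is $q^{h^0(E_0)}\prod q^{h^0(\Hom(E_c,E_{c+1}))}$. Substitute $E_c\otimes\kappa^{c+1}$ for $E_c$ and use $q^{h^0}=\vartheta\,q^{\chi/2}$. The integral becomes $\prod_c(q^{\beta_c}Q)^{(g-1)(c+1)n_c}\,\mathcal I_\lambda$, evaluated at the characters $\eta\,y_c^{\deg}$ with
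$$y_c=q^{\beta_c+(n_{c-1}-n_{c+1}+[c=0])/2}\,Q=q^{(e_{c-1/2}+e_{c+1/2})/2}\,Q .$$
The product of the $y_c$ over a hook is $q^{a+1/2}Q^h$. Hence $\Xi(\omega^\square)=(q^aQ^h)^{1-g}L(\eta^h,q^aQ^h)$. Finally,
$$
-s_\lambda+\sum_c(c+1)n_c\beta_c+\sum_c\binom{n_c}2=\sum_{c>0}cn_c+\sum_c\binom{n_c}2=\sum_\square a,
\qquad \sum_c(c+1)n_c=\sum_\square(1+a-l).
$$
Multiplying the factors gives the formula.
\end{proof}

\subsection{Version with flags}

For a matrix $\theta$ over $\Fq$ put
$$\mathcal S_\theta[X]=\sum_\nu x^\nu\,\#\{\theta\text{-stable flags with steps }\nu_1,\nu_2,\dots\}.$$
This is a symmetric function. Let $\varepsilon$ be a line bundle of degree $0$ with $\eta(\varepsilon)=1$. Define
$$
\mathcal Z_{C,\eta}=\sum_{n\ge0}Q^{n(1-g)}\oint q^{h^0(E)}\sum_{\substack{\theta\in H^0(\End E\otimes\varepsilon)\\ \text{nilpotent}}}\ \prod_{j=1}^k\mathcal S_{\theta(p_j)}[X_j]\ \eta(\det E)\,Q^{\deg E}.
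$$
The coefficients of the integrand are theta functions of type (B).

\begin{thm}\label{flags}
$\displaystyle\mathcal Z_{C,\eta}=\sum_\lambda\mathcal H_\lambda(C,\eta)\prod_{j=1}^k\tH_\lambda[X_j;qQ,Q^{-1}]$.
\end{thm}

\begin{proof}
Apply Theorem \ref{JK}. In each graded integral, twisting $E_c$ by a power of $\varepsilon$ removes $\varepsilon$ and does not change the character. At $p_j$ the equivariant functional is unique up to a scalar. It is non-zero on the standard test function, by Proposition \ref{hookprod}. Hence
$$\mathcal Z_{C,\eta}=\sum_\lambda\mathcal H_\lambda(C,\eta)\prod_jC_\lambda[X_j].$$
The symmetric functions $C_\lambda$ have degree $|\lambda|$ and coefficients in $\mathbb C(Q)$, and $C_\lambda[1]=1$. They depend only on $q$, because $\eta(p_j)=1$. We determine them on $\mathbb P^1$ with $\eta=1$, using the two-variable series of Corollary \ref{twosided}. Put $M=(1-qQ)(1-Q^{-1})$ and $\Exp[X]=\exp\sum_ip_i[X]/i$.

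\emph{Two points.} A bundle on $\mathbb P^1$ with flags at two points is a direct sum of line bundles with flags. Such a line bundle is labelled $(d,i,j)$, by its degree and the two flag steps in which it appears. The Krull--Schmidt theorem and the identity
$$\sum_u\frac{q^{u^2-u}}{|GL_u(\Fq)|}T^u=\exp\sum_i\frac{T^i}{i(q^i-1)}$$
express the two-variable series as an exponential of a sum over these line bundles. At $Q_\pm=Q$ we have
\begin{equation}\label{rankone}
\frac1{q-1}\Bigl(\sum_{\chi>0}q^\chi Q^\chi+\sum_{\chi\le0}Q^\chi\Bigr)=-\frac1M
\end{equation}
as a rational function, and likewise with $q^i,Q^i$ in place of $q,Q$. Writing $\mathcal H_\lambda=\mathcal H_\lambda(\mathbb P^1,1)$, we obtain
\begin{equation}\label{cauchy}
\sum_\lambda\mathcal H_\lambda\,C_\lambda[X_1]C_\lambda[X_2]=\Exp[-X_1X_2/M].
\end{equation}

\emph{Two points and a line.} Add a line in the fibre at a third point. Such an object is the sum of one indecomposable containing the line and of line bundles as before. As in Lemma \ref{orbits}, the indecomposables are the sums of line bundles with no maps between them, the line being diagonal.

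There is a non-zero map $(d,i,j)\to(d',i',j')$ exactly when $d'-d\ge[i'>i]+[j'>j]$. So for two summands with $d\le d'$ there are two possibilities. Either $d=d'$ and the labels are in strictly opposite order, or $d'=d+1$, $i'>i$ and $j'>j$. It follows that there is exactly one indecomposable for each total degree and each pair of $n$-element sets of labels. It has only scalar endomorphisms and satisfies $h^0=\max(\chi,0)$.

Let $b_\lambda$ be the coefficient of $x_1x_2^{n-1}$ in $C_\lambda$, and let $\mathsf e_n$ be the elementary symmetric function. By (\ref{rankone}),
$$
\sum_\lambda\mathcal H_\lambda\,b_\lambda\,C_\lambda[X_1]C_\lambda[X_2]=-\frac1M\Exp[-X_1X_2/M]\sum_{n\ge1}\mathsf e_n[X_1]\mathsf e_n[X_2].
$$

\emph{Comparison.} We recall two facts from \cite{GHT}. First, $\tH_\lambda=\tH_\lambda[\,\cdot\,;qQ,Q^{-1}]$ also satisfies (\ref{cauchy}). Second, it is an eigenvector of the operator
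$$\Delta:\phi\mapsto\phi[X+M/u]\Exp[-uX]\big|_{u^0},$$
with eigenvalue $1-M\sum_{(i,j)\in\lambda}(qQ)^{j-1}Q^{1-i}$. These eigenvalues are distinct, since they determine the contents of $\lambda$.

The operator $\Delta$, acting on $X_1$, multiplies the right side of (\ref{cauchy}) by $\sum_{n\ge0}\mathsf e_n[X_1]\mathsf e_n[X_2]$. That kernel is non-degenerate, so the $C_\lambda$ form a basis. Our two identities now give $\Delta C_\lambda=(1-Mb_\lambda)C_\lambda$. Since $\tH_\lambda[1]=1$, there is a permutation $\lambda\mapsto\bar\lambda$ with $C_\lambda=\tH_{\bar\lambda}$. By (\ref{cauchy}), $\mathcal H_\lambda=\mathcal H_{\bar\lambda}$.

The poles in $Q$ of $\mathcal H_\lambda=\prod Q^{2l+1}(1-q^aQ^h)^{-1}(1-q^{a+1}Q^h)^{-1}$ determine the multiset of pairs $(a,h)$. Hence $\mathcal H_\lambda(C,\eta)=\mathcal H_{\bar\lambda}(C,\eta)$ for all $C$ and $\eta$, and the theorem follows.
\end{proof}

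\section{Applications}\label{app}

We return to the complex curve of the introduction and prove Theorem \ref{main}. Write $\pi_*\mathcal O=\mathcal O\oplus\varepsilon$ and let $\eta$ be the corresponding sign local system. The lifts $\tilde p_j$ trivialize both at $p_j$. We write $m=m_\mu$.

\subsection{Spectral curves}

In the total space of $K_C(D)\otimes\varepsilon$, blow up the points $\zeta_{j,i}$ over $p_j$ and remove the strict transforms of the fibres over $D$. The resulting surface $S$ has canonical bundle $\varepsilon$.

The Hitchin base $B_\mu$ parametrizes the proper curves $\Sigma\subset S$ of degree $n$ over $C$ which meet the exceptional curves with multiplicities $\mu_{j,i}$. These are linear conditions on the characteristic polynomial, so $B_\mu$ is an affine space or is empty. We have $\Sigma^2=2m$ and $\chi(\mathcal O_\Sigma)=-m$. Every $\Sigma$ is reduced, being unramified over $p_1$.

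We use the spectral correspondence for $S$ and for its double cover \cite{DDP}, in two ways.
\begin{itemize}
\item Rank one torsion-free sheaves on the curves $\Sigma$ correspond to pairs $(E,\Phi)$ on $C$, where $\Phi\in H^0(\End E\otimes K_C(D)\otimes\varepsilon)$ has residues in the prescribed orbits.
\item The fibre of $f$ at $\Sigma$ consists of the hermitian self-dual rank one torsion-free sheaves on $\widetilde\Sigma=\Sigma\times_C\tC$.
\end{itemize}
Let $\mathcal C^{[d]}_\mu\to B_\mu$ be the relative Hilbert scheme of $d$ points. Let $\eta^{[d]}$ be the local system on it obtained from $\eta^{\boxtimes d}$ on $\mathrm{Sym}^dC$. We denote by $\bar\Sigma$ the normalization and by $\delta(\Sigma)$ the length of $\mathcal O_{\bar\Sigma}/\mathcal O_\Sigma$.

\begin{lemma}\label{geom}
\begin{enumerate}
\item $\eta$ is non-trivial on each component of $\bar\Sigma$.
\item If $B_\mu\neq\emptyset$, it has dimension $m$, the locus $\delta=d$ has codimension at least $d$, and all $\mathcal C_\mu^{[d]}$ are smooth.
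\item $\M_\mu$ is smooth and Deligne--Mumford, $f$ is proper, and $H^i_c(\M_\mu)$ is pure of weight $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise the component lifts to a spectral curve over $\tC$. The lift has residues $\zeta_{j,i}$ at $\tilde p_j$ with some multiplicities $\nu$, and residues $-\zeta_{j,i}$ at $\tau\tilde p_j$ with some multiplicities $\nu'$, where $\nu+\nu'\le\mu$. The residue theorem then contradicts (\ref{generic}).

(2) The normal bundle of $\Sigma$ is $K_\Sigma\otimes\varepsilon$. Its product with the conductor ideal is the direct image of $K_{\bar\Sigma}\otimes\varepsilon$. By (1), neither sheaf has $H^1$. So $T_\Sigma B_\mu$ has dimension $m$ and surjects onto the quotient of the normal bundle by the conductor, which has length $\delta$. The kernel contains the tangent spaces to equigeneric families at their general points \cite{DH}. This gives the bound on the codimension. The same surjectivity is the criterion for smoothness of all relative Hilbert schemes \cite[Theorem 8]{MS}, and that criterion depends only on the singularities.

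(3) By (1) there is no $\Phi$-invariant isotropic subbundle, so every object is stable. Stable objects have no infinitesimal automorphisms, and dually no obstructions. Properness is the valuative criterion for semistable Higgs bundles \cite{Fa}; see also \cite{LN}.

Choose small parabolic weights satisfying (\ref{generic}). The stable parabolic objects with eigenvalues $u\zeta$, $u\in\mathbb C$, then form a smooth family over $\mathbb C$ with proper Hitchin map. Scaling $\Phi$ makes its total space semiprojective. The fibres of such a family have pure cohomology; see \cite[Theorem B.1]{HLRV} and \cite[\S1]{HV}. That argument applies unchanged to orbifolds.
\end{proof}

\subsection{Hilbert schemes and the Hitchin map}

Let $\mathbb V$ be the local system $H^1(\Sigma,\eta)$ on the locus of smooth curves, which is dense by Lemma \ref{geom}(2). We normalize $\IC$ complexes to start in degree $0$. We write $\mathfrak w=\sum(-1)^i\dim\Gr^W_jH^i_c\;t^j$ for the weight polynomial.

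\begin{prop}\label{macd}
The direct image of $\eta^{[d]}$ on $B_\mu$ is $\IC(\wedge^d\mathbb V)[-d]$.
\end{prop}

\begin{proof}
Over the smooth curves this follows from the K\"unneth formula and Lemma \ref{geom}(1). Suppose the decomposition theorem gives other summands. Let $Z$ be maximal among their supports, of codimension $c>0$, and let $\Sigma$ be a general point of $Z$.

By relative hard Lefschetz, one of these summands contributes to $H^i(\Sigma^{[d]},\eta^{[d]})$ for some $i\ge d+c$. All summands with support $Z$ are pure at $\Sigma$, so they cannot cancel in $\mathfrak w$. The summand $\IC(\wedge^d\mathbb V)[-d]$ contributes only in degrees, and hence weights, less than $d+c$. Therefore $\mathfrak w(\Sigma^{[d]},\eta^{[d]})$ has degree at least $d+c$.

On the other hand, stratifying by supports gives
$$
\sum_dQ^d\,\mathfrak w(\Sigma^{[d]},\eta^{[d]})=(1-tQ)^{\dim H^1(\bar\Sigma,\eta)}\,\mathsf N(Q),\qquad
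\mathsf N(Q)=\prod_{p}(1-Q)^{b_p}\sum_dQ^d\,\mathfrak w(\Sigma^{[d]}_p).
$$
Here $p$ runs over the singular points, $b_p$ is the number of branches, and $\Sigma^{[d]}_p$ is the punctual Hilbert scheme. If $\delta=0$ then $\mathsf N=1$, and the degree is at most $d$.

Let $\delta>0$. Take an integral rational curve $\Sigma'$ with the same singularities. By \cite[Theorem 8]{MS}, it lies in a family over a $\delta$-dimensional base whose relative Hilbert schemes are smooth. We have $\mathsf N=(1-Q)(1-t^2Q)\sum Q^d\mathfrak w(\Sigma'^{[d]})$. By \cite[Theorem 1]{MS}, the coefficient of $Q^j$ in $\mathsf N$ is therefore the weight polynomial of the stalk of $\IC(\wedge^jR^1)[-j]$. That stalk lies in degrees, and hence weights, less than $j+\delta$. So $\mathfrak w(\Sigma^{[d]},\eta^{[d]})$ has degree less than $d+\delta$. Since $\delta\le c$, this is a contradiction.
\end{proof}

We use Ng\^o's support theorem in the following form; see \cite[\S\S7.2, 7.4]{Ng}, and \cite{dCRS} over $\mathbb C$. Let $f$ be proper of relative dimension $m$, with smooth source. Let a smooth commutative group $\mathcal P$ of relative dimension $m$ act on it, with affine stabilizers and polarizable Tate module. Suppose that the locus where the affine part of $\mathcal P$ has dimension $d$ has codimension at least $d$. Let $Z$ be a support of an isotypic part of $Rf_*\mathbb Q$ for the component groups. Then:
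\begin{itemize}
\item near its general point, $Z$ is the support of a direct summand of the same part of $R^{2m}f_*\mathbb Q$;
\item the abelian part of $\mathcal P$ has dimension $m-\operatorname{codim}Z$ at that point;
\item the summands with support $Z$ form a free module over the homology of this abelian part.
\end{itemize}

Every multiplicity vector $\nu\le\mu$ again satisfies (\ref{generic}). Put $r_\nu=m_\mu-m_\nu-m_{\mu-\nu}$ and
$$\mathsf P_\nu=\sum_{d,i}\dim H^i_c(\mathcal C^{[d]}_\nu,\eta^{[d]})\,Q^dt^i,\qquad \mathsf P_0=1.$$

\begin{prop}\label{endo}
We have
$$\sum\dim\Gr^P_pH_c^i(\M_\mu)\,Q^pt^i=\sum_{\nu\le\mu}(t^2Q)^{r_\nu}\,\mathsf P_\nu\,\mathsf P_{\mu-\nu},$$
and each $H^i_c(\mathcal C^{[d]}_\nu,\eta^{[d]})$ is pure of weight $i$.
\end{prop}

\begin{proof}
We follow \cite{LN}. Let $\mathcal P_\Sigma$ be the Prym stack of line bundles on $\widetilde\Sigma$ with trivialized norm. It maps onto the Prym stack of $\bar\Sigma$, with connected affine kernel of dimension $\delta(\Sigma)$. By Lemma \ref{geom}(1), the Prym stack of each component of $\bar\Sigma$ has two components. Hence $\pi_0(\mathcal P_\Sigma)=(\mathbb Z/2)^{\mathrm{Irr}\,\Sigma}$. The abelian part has $H^1$ equal to $H^1(\bar\Sigma,\eta)$.

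The invertible sheaves in $f^{-1}(\Sigma)$ form a $\mathcal P_\Sigma$-torsor, since the norm is surjective. They are dense, and stabilizers are affine, by the product formula \cite[\S\S4.15, 4.16]{Ng}. The Weil pairing gives a polarization. With Lemma \ref{geom}(2), the support theorem applies.

The $n$ points $y_i$ of $\Sigma$ over $p_1$ give sections $\mathcal O(\tilde y_i-\tau\tilde y_i)$ of $\mathcal P$. They define a surjection from the constant sheaf $(\mathbb Z/2)^n$ onto $\pi_0(\mathcal P)$. By the homotopy lemma of \cite{LN}, the perverse cohomology of $Rf_*\mathbb Q$ decomposes under $(\mathbb Z/2)^n$. We index the characters by subsets $I\subset\{1,\dots,n\}$.

The $I$-part is supported on the set of curves $\Sigma_1+\Sigma_2$ such that $\Sigma_1$ contains exactly the $y_i$ with $i\in I$. This set is the disjoint union of the images of the finite injective maps $B_\nu\times B_{\mu-\nu}\to B_\mu$, over the $\nu$ whose first row is the indicator of $I$. Such an image has codimension $r_\nu$.

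On each image the $I$-part of $R^{2m}f_*\mathbb Q$ is a local system of rank one. It is trivial, because $B_\nu\times B_{\mu-\nu}$ is an affine space. So the image is the only support there.

At its general point $\Sigma_1$ and $\Sigma_2$ are smooth. By duality the summands lie in degrees between $2r_\nu$ and $2m$. They form a free module over an exterior algebra on $2m-2r_\nu$ generators, and have rank one in the top degree. They are therefore
$$\bigoplus_{d,d'}\IC(\wedge^d\mathbb V)\boxtimes\IC(\wedge^{d'}\mathbb V)\,[-d-d'-2r_\nu],$$
and the term $(d,d')$ has perversity $d+d'+r_\nu$. Proposition \ref{macd} now gives the formula.

In particular $H^*_c(\mathcal C_\nu^{[d]},\eta^{[d]})$ is a summand of $H_c^*(\M_\nu)$, as a mixed Hodge structure. It is pure by Lemma \ref{geom}(3).
\end{proof}

\subsection{Counting points}

Spread out the data and reduce modulo a general closed point. After a finite extension of the residue field $\Fq$, the assumptions of sections \ref{theta} and \ref{loc} hold for $(C,\eta,\varepsilon)$ and for $(\tC,1,\mathcal O)$. On $\tC$ we mark the $2k$ points $\tilde p_j,\tau\tilde p_j$, with alphabets $X_j',X_j''$. We now write $\eta$ also for the trace function of the local system.

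\begin{prop}\label{count}
$$
\sum_dQ^{d-m}\sum_{Z\in\mathcal C^{[d]}_\mu(\Fq)}\eta^{[d]}(Z)=q^m\,[x^\mu]\ \mathcal Z_{C,\eta}[X]\cdot\mathcal Z_{\tC,1}[X,X]^{-1/2}.
$$
\end{prop}

\begin{proof}
\emph{Step 1.} Since $\Sigma$ is Gorenstein, dualizing the ideal of $Z\subset\Sigma$ identifies the points $Z$ with the triples $(E,\Phi,s)$ in which $s\in H^0(E)$ is generically a cyclic vector for $\Phi$. We have $\chi(E)=d-m$. The determinant of the direct image of $\mathcal O_\Sigma$ is a product of powers of $K_C$, $\varepsilon$ and the $\mathcal O(p_j)$. Hence $\eta^{[d]}(Z)=\eta(\det E)$.

Fix one of the finitely many characteristic polynomials. It is separable, and we use case (B) for it. Over $\K_{p_0}$ there are finitely many orbits. The cyclic pairs form one open orbit. Any other pair is split, since $s$ then vanishes in one factor of the \'etale algebra generated by $\Phi$.

For any test function, the sum over cyclic pairs is bounded by a sum over the overlattices of one fixed bundle. It therefore converges for small $|Q|$. By Lemma \ref{unique}(2), the left side of the proposition equals
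\begin{equation}\label{step1}
Q^{n(1-g)}\oint\#\{\Phi\}\;q^{h^0(E)}\,\eta(\det E)\,Q^{\deg E}.
\end{equation}

\emph{Step 2.} Fix a non-trivial additive character $\psi$ of $\Fq$. By Serre duality, residues $R_j$ come from some $\Phi$ exactly when $\sum_j\tr R_j\theta(p_j)=0$ for all $\theta\in H^0(\End E\otimes\varepsilon)$. A matrix in the $j$-th orbit determines a unique flag of type $\mu_j$ on whose graded pieces it acts by the $\zeta_{j,i}$. Summing $\psi$ over $\theta$ and over these matrices, and using Riemann--Roch, we get
$$
\#\{\Phi\}=q^m\sum_{\theta\in H^0(\End E\otimes\varepsilon)}\ \prod_j\ \sum_{\substack{\theta(p_j)\text{-stable flags}\\ \text{of type }\mu_j}}\psi\Bigl(\sum_i\zeta_{j,i}\tr(\theta(p_j)|\mathrm{gr}_i)\Bigr).
$$
The flag at $p_1$ is complete, so only those $\theta$ with all eigenvalues in $\Fq$ contribute.

\emph{Step 3.} Decompose $E$ into the generalized eigenspaces of $\theta^2\in\End E$. On the part with eigenvalue $0$, $\theta$ is nilpotent. On the part with eigenvalue $\alpha^2\ne0$, the semisimple part of $\theta/\alpha$ defines a $\pi_*\mathcal O$-module structure. So this part is $\pi_*E'$, and $\theta=\alpha+\theta'$ with $\theta'$ a nilpotent endomorphism of $E'$. Its fibre at $p_j$ is $E'_{\tilde p_j}\oplus E'_{\tau\tilde p_j}$, where $\theta$ has the eigenvalues $\alpha$ and $-\alpha$. Also $\eta(\det\pi_*E')=1$.

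Stable flags decompose along the eigenspaces. The quantities $h^0$, $\chi$ and $d_\pm$ are additive and are preserved by $\pi_*$. So the two-variable series of Corollary \ref{twosided} factors, and (\ref{step1}) equals
$$
q^m\,[x^\mu]\ \mathcal Z_{C,\eta}[X]\prod_{\alpha\in\Fq^\times/\pm1}\mathcal Z_{\tC,1}\bigl[x_{j,i}\psi(\alpha\zeta_{j,i}),\ x_{j,i}\psi(-\alpha\zeta_{j,i})\bigr].
$$
The series $\mathcal Z_{\tC,1}$ is symmetric in $X'$ and $X''$. Take the logarithm of the product. A monomial $x'^\nu x''^{\nu'}$ of $\log\mathcal Z_{\tC,1}$ with $\nu+\nu'\le\mu$ acquires the factor
$$\tfrac12\sum_{\alpha\ne0}\psi\bigl(\alpha(\zeta\cdot\nu-\zeta\cdot\nu')\bigr)=-\tfrac12,$$
by (\ref{generic}). Other monomials do not affect the coefficient of $x^\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{count} holds over all finite extensions of $\Fq$, and for every $\nu\le\mu$ in place of $\mu$. By Theorem \ref{flags}, each coefficient in $Q$ of its right side is a fixed polynomial in $q$ and in the Frobenius eigenvalues on $H^1(C)$ and $H^1(C,\eta)$. These spaces have dimensions $2g$ and $2g-2$, and their sum is $H^1(\tC)$.

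By the trace formula and the comparison of weights \cite{De}, the weight polynomial $\mathfrak w(\mathcal C_\nu^{[d]},\eta^{[d]})$ is obtained by substituting $t^2$ for $q$ and $t$ for each eigenvalue. By the purity in Proposition \ref{endo}, changing the sign of $t$ gives the Poincar\'e polynomial. These substitutions turn $\mathcal Z_{C,\eta}$ into $\Omega$ and $\mathcal Z_{\tC,1}[X,X]$ into $\Omega_*$. Thus
$$\mathsf P_\nu=(t^2Q)^{m_\nu}\,[x^\nu]\ \Omega\,\Omega_*^{-1/2}.$$
Insert this in Proposition \ref{endo} and use $r_\nu+m_\nu+m_{\mu-\nu}=m_\mu$.
\end{proof}

\begin{remark}
For $n=1$ the formula gives $2t^{2g-2}(1+tQ)^{2g-2}$, the polynomial of two copies of the cotangent bundle of the Prym variety.

For $n=2$ and $g=k=1$ we get
$$
[x^\mu]\frac{\Omega^2}{\Omega_*}=2\Bigl(1+(1+t^2Q)\,\mathsf Z_1(t^2Q^2)+(1+Q^{-1})\,\mathsf Z_1(Q^2)-\mathsf Z_1(Q)\Bigr)=2\,(Q^{-1}+2+t^2Q).
$$
All poles cancel, as the theorem requires. Each of the two components is an elliptic surface with $b_2=3$.
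\end{remark}

\begin{thebibliography}{dCRS}
\bibitem[AH]{AH} P. Achar, A. Henderson, \emph{Orbit closures in the enhanced nilpotent cone}, Adv. Math. 219 (2008).
\bibitem[Ar]{Ar} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978).
\bibitem[BGP]{BGP} I. Bernstein, I. Gelfand, V. Ponomarev, \emph{Coxeter functors and Gabriel's theorem}, Russian Math. Surveys 28 (1973).
\bibitem[Br]{Br} M. Brion, \emph{Points entiers dans les poly\`edres convexes}, Ann. Sci. \'ENS 21 (1988).
\bibitem[BZ]{BZ} I. Bernstein, A. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[CDDP]{CDDP} W.-y. Chuang, D.-E. Diaconescu, R. Donagi, T. Pantev, \emph{Parabolic refined invariants and Macdonald polynomials}, Comm. Math. Phys. 335 (2015).
\bibitem[CDP]{CDP} W.-y. Chuang, D.-E. Diaconescu, G. Pan, \emph{Wallcrossing and cohomology of the moduli space of Hitchin pairs}, Commun. Number Theory Phys. 5 (2011).
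\bibitem[dCRS]{dCRS} M. de Cataldo, A. Rapagnetta, G. Sacc\`a, \emph{The Hodge numbers of O'Grady 10 via Ng\^o strings}, J. Math. Pures Appl. 156 (2021).
\bibitem[DDP]{DDP} D.-E. Diaconescu, R. Donagi, T. Pantev, \emph{BPS states, torus links and wild character varieties}, Comm. Math. Phys. 359 (2018).
\bibitem[De]{De} P. Deligne, \emph{Poids dans la cohomologie des vari\'et\'es alg\'ebriques}, Proc. ICM Vancouver (1974).
\bibitem[DH]{DH} S. Diaz, J. Harris, \emph{Ideals associated to deformations of singular plane curves}, Trans. AMS 309 (1988).
\bibitem[Fa]{Fa} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[GHT]{GHT} A. Garsia, M. Haiman, G. Tesler, \emph{Explicit plethystic formulas for Macdonald $q,t$-Kostka coefficients}, S\'em. Lothar. Combin. 42 (1999).
\bibitem[HLRV]{HLRV} T. Hausel, E. Letellier, F. Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties}, Duke Math. J. 160 (2011).
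\bibitem[HP]{HP} T. Hausel, N. Proudfoot, \emph{Abelianization for hyperk\"ahler quotients}, Topology 44 (2005).
\bibitem[HV]{HV} T. Hausel, F. Rodriguez-Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque 370 (2015).
\bibitem[JK]{JK} L. Jeffrey, F. Kirwan, \emph{Localization for nonabelian group actions}, Topology 34 (1995).
\bibitem[JZ]{JZ} H. Jacquet, D. Zagier, \emph{Eisenstein series and the Selberg trace formula II}, Trans. AMS 300 (1987).
\bibitem[LN]{LN} G. Laumon, B. C. Ng\^o, \emph{Le lemme fondamental pour les groupes unitaires}, Ann. of Math. 168 (2008).
\bibitem[Me]{Me} A. Mellit, \emph{Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer fibers}, Ann. of Math. 192 (2020).
\bibitem[MN]{MN} K. McGerty, T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
\bibitem[Mo]{Mo} S. Mozgovoy, \emph{Solutions of the motivic ADHM recursion formula}, IMRN (2012).
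\bibitem[Mon]{Mon} S. Monavari, \emph{The refined local Donaldson--Thomas theory of curves}, preprint.
\bibitem[MS]{MS} L. Migliorini, V. Shende, \emph{A support theorem for Hilbert schemes of planar curves}, J. Eur. Math. Soc. 15 (2013); arXiv:1107.2355.
\bibitem[MY]{MY} D. Maulik, Z. Yun, \emph{Macdonald formula for curves with planar singularities}, J. Reine Angew. Math. 694 (2014).
\bibitem[Ng]{Ng} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[OA]{OA} OpenAI, \emph{The equivariant cohomological Hikita conjecture for arbitrary quivers}, preprint (2026), github.com/openai/math.
\bibitem[Sc]{Sc} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).
\bibitem[Sh]{Sh} C. Shu, \emph{$E$-polynomials of generic $GL_n\rtimes\langle\sigma\rangle$-character varieties: unbranched case}, arXiv preprint.
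\bibitem[Sz]{Sz} Zs. Szil\'agyi, \emph{Equivariant Jeffrey--Kirwan localization theorem in non-compact setting}, arXiv preprint (2013).
\bibitem[Y]{Y} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, Duke Math. J. 156 (2011).
\end{thebibliography}
\end{document}
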